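# Exponentially improved upper bounds for (2,1)-separating systems and trifferent codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subset of the binary Hamming cube with no three points on a line has at most $2^{(1/2-c)n}$ elements, for an absolute $c>0$ and all large $n$. More generally, over every fixed alphabet the optimal rate of $s$-frameproof codes is strictly less than $1/s$. The same method gives the first exponential improvement of the upper bound in the trifference problem: a trifferent code of large length $n$ has at most $(3/2-c)^n$ words. No linearity is assumed.

## 1. Introduction

### Separating systems

A code $C\subseteq\mathbb Z_q^n$ is *$s$-frameproof* if, for every $y\in C$ and all $x^1,\dots,x^s\in C\setminus\{y\}$, some coordinate $i$ has $y_i\notin\{x^1_i,\dots,x^s_i\}$. Put
$$R_q(s)=\limsup_{n\to\infty}\frac1n\log_q\max|C|,$$
where the maximum is over $s$-frameproof codes of length $n$.

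For $s=2$ these are the $(2,1)$-separating systems of Friedman, Graham and Ullman [7]. They are the sets in which no three distinct points satisfy the triangle inequality with equality. For $q=2$ they are also the subsets of the cube that determine only acute angles [15].

Write $\rho=R_2(2)$. The classical bounds, found in Körner [9], are
$$1-\tfrac12\log_23\le\rho\le\tfrac12 .$$
Randriambololona [14] showed that the lower bound is not sharp. He also proved $R_q(2)\ge\frac12-\frac1{2(\sqrt q-1)}$ for square prime powers $q\ge25$.

The general upper bound is $R_q(s)\le1/s$; see Blackburn [4]. Better bounds are known for linear codes, and for $s$ large in terms of $q$ (see [16]). To my knowledge, the bound $R_q(2)\le1/2$ had not been improved for any $q$.

**Theorem 1.** *For all integers $q,s\ge2$ we have $R_q(s)<1/s$. In particular, $\rho<1/2$.*

### Trifference

A ternary code is *trifferent* if any three distinct codewords take three different values in some coordinate. Let $\operatorname{Tr}(n)$ be the largest size of such a code of length $n$.

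The classical upper bound is $\operatorname{Tr}(n)\le2(3/2)^n$; see Elias [6]. Its constant was improved in [5, 11]. Bhandari and Khetan gained a factor $n^{-2/5}$ in [1], and in [2] they obtained the best previous bound,
$$\operatorname{Tr}(n)=O\big(n^{-1/2}(3/2)^n\big).$$
Exponential improvements were known for linear codes [3, 13], but not for general codes. From below, the bound $(9/5)^{n/4}$ of Körner and Marton [10] was recently improved by Yuan and Zhu [17] and by Bhandari and Khetan [2], who obtain $\Omega(1.162579^n)$.

**Theorem 2.** *There is an absolute $c>0$ such that $\operatorname{Tr}(n)\le(3/2-c)^n$ for all large $n$.*

Thus the zero-error capacity of Elias's $3/2$ channel with lists of size two is strictly below its Shannon capacity. Choosing three random symbols in each coordinate also shows that perfect 3-hash codes over any alphabet of size $b\ge3$ have optimal rate strictly below $\log_2(b/2)$.

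We do not compute the improvements in either theorem, and the exact exponents remain open.

### Method

Both proofs expand a weighted count of forbidden triples by degree. A suitable low-degree truncation of the count is large, by positivity. Near-orthogonality of codewords makes the intermediate degrees negligible. The absence of forbidden triples itself gives an $L^2$ bound that controls the high degrees. This is a transference argument in the spirit of [8], although we use no result from that work.

Section 3 proves Theorem 1. Section 4 treats nearly orthogonal trifferent codes in which one symbol is rare, and Section 5 reduces Theorem 2 to that case. The idea of passing to codes with a rare symbol is due to Bhandari and Khetan [1].

We write $\alpha\ll\beta$ when the positive constant $\alpha$ is chosen sufficiently small in terms of $\beta$ and all previously chosen constants. We write $\binom m{\le d}=\sum_{i\le d}\binom mi$ and use the standard entropy bounds for binomial coefficients.

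## 2. Two elementary lemmas

**Lemma 3.** *Let $\beta>0$. Let $w,e_1,e_2,\dots$ be real vectors of norm at most $1$, with $\langle e_i,e_j\rangle\le\beta$ for $i\ne j$. Then at most $2/\beta$ indices satisfy $|\langle w,e_i\rangle|\ge\sqrt{2\beta}$.*

*Proof.* Suppose $s$ of these inner products have the same sign. Summing the corresponding vectors gives $2\beta s^2\le\|\sum e_i\|^2\le s+\beta s^2$, so $s\le1/\beta$. ∎

**Lemma 4.** *Let $c\in\{\pm1\}^M$ satisfy $|\sum c_i|\le\lambda M$, where $0<\lambda\le1$, and let $1\le a\le\lambda^2M$. The average of $\prod_{i\in A}c_i$ over all $a$-subsets $A$ has absolute value at most $(5\lambda)^a$.*

*Proof.* We have $|1+zc_i|\le\exp(c_i\operatorname{Re}z+|z|^2/2)$. Hence $|\prod_i(1+zc_i)|\le e^{3a/2}$ on the circle $|z|=a/(\lambda M)$. By Cauchy's estimate, the coefficient of $z^a$ has absolute value at most $(e^{3/2}\lambda M/a)^a\le(5\lambda)^a\binom Ma$. ∎

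## 3. Proof of Theorem 1

We first treat $s=2$. A 2-frameproof code $C\subseteq\mathbb Z_q^n$ has the following property.

$(*)$ If distinct codewords $x,y$ agree outside a set $S$, then no codeword other than $y$ agrees with $y$ on $S$.

**Lemma 5.** *For every $S\subseteq[n]$, at most $4qn\,q^{|S|}$ ordered pairs of distinct codewords agree outside $S$.*

*Proof.* Partition $C$ by the values outside $S$. For an integer $0\le b<|S|$, consider the parts whose size lies in $[2q^b,2q^{b+1})$. Remove $b$ coordinates from $S$ to obtain $S'$. In each of these parts, at least half of the words agree outside $S'$ with another word. By $(*)$ there are at most $q^{|S'|}$ such words altogether. These parts therefore contain at most $2q^{|S|-b}$ words, and at most $4q^{|S|+1}$ ordered pairs. Sum over $b$. ∎

Suppose, for a contradiction, that $|C|\ge q^{n/2-o(n)}$ along a sequence $n\to\infty$. Choose
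$$\gamma\ll\beta\ll\zeta\ll\eta\ll\theta\ll1/q .$$
Put $k=\lfloor\gamma n\rfloor$, $d_0=\lfloor\zeta k\rfloor$ and $d_1=\lfloor\theta k\rfloor$.

In this section, $X\lesssim Y$ means that $X\le e^{\varepsilon k}Y$ for large $n$, where $\varepsilon$ can be made arbitrarily small, for fixed $q,\theta,\eta$, by the choice of $\zeta,\beta,\gamma$.

Fix a set $U$ of $N=\lfloor n/2\rfloor+k$ coordinates. Partition $C$ into *classes* by the values outside $U$. The number of classes is at most $q^{n-N}\le q^{-k+o(n)}|C|$.

For a tuple $T$, we also write $T$ for its set of entries, and $|T|$ for the size of that set. If $T$ is uniform in $V^\ell$, each entry repeats an earlier one with conditional probability at most $\ell/|V|$. Hence
$$\mathbb E\,q^{\ell-|T|}\le(1+q\ell/|V|)^\ell. \tag{1}$$
Write $y\equiv_Tz$ if $y$ and $z$ agree on $U\setminus T$.

### Step 1. Cleaning the code

For $x,y$ in the same class, let $A(x,y)\subseteq U$ be their agreement set in $U$. Apply Lemma 5 to $S=U\setminus T$, and average over $T\in U^\ell$ with $\ell=\lfloor\beta N/(2q)\rfloor$. By (1),
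$$\sum_{x\ne y\text{ in one class}}\big(q|A(x,y)|/N\big)^\ell\le4qn\,q^N(1+\beta/2)^\ell .$$
So at most $q^Ne^{-cn}$ of these pairs have $|A(x,y)|\ge(1+\beta)N/q$, where $c=c(q,\beta)>0$. Since $\gamma\ll\beta$, this number is $o(|C|)$. Delete all words belonging to such pairs.

Next put
$$\nu(y)=\sum_{z\in C}\mathbb E_{T\in U^k}\,q^{-|T|}\mathbf 1[y\equiv_Tz].$$
Use Lemma 5 with $S=U^c\cup T$ for the terms $z\neq y$, and (1) for the terms $z=y$. This gives $\sum_y\nu(y)\lesssim q^{-k}|C|$. Delete the words for which $\nu(y)$ exceeds four times its average.

Finally, delete the classes that now have fewer than $|C|/(4q^{n-N})$ words. The remaining set $B$ has at least $|C|/4$ words. Each of its classes has at least $q^{k-o(n)}$ words, and
$$q^N/|B|\lesssim q^k,\qquad \nu(y)\lesssim q^{-k}\quad(y\in B). \tag{2}$$

### Step 2. Weights with a gap in their spectrum

For $x\in B$ define a vector indexed by $U\times\mathbb Z_q$ by
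$$e_x(i,v)=N^{-1/2}\big(\mathbf 1[x_i=v]-1/q\big).$$
These vectors have norm at most $1$. Within a class, their pairwise inner products are at most $\beta$.

Fix $y\in B$ and $V\subseteq U$, and apply Lemma 3 with $w(i,v)=N^{-1/2}\mathbf 1[i\in V,\ y_i=v]$. All but $2/\beta$ words $x$ in the class of $y$ satisfy
$$\big|\,|V\cap A(x,y)|-|V|/q\,\big|\le\sqrt{2\beta}\,N .$$
Now choose agreement sets greedily, applying this with $V=U$ and with $V$ equal to each set already chosen. We obtain a family $\mathcal A_y$ of $K\ge q^{k-o(n)}$ sets $A(x,y)$ with $x\ne y$, where $K$ does not depend on $y$. Each set has density $1/q+O(\sqrt\beta)$ in $U$. Any two meet in density $1/q^2+O(\sqrt\beta)$.

The functions $c_A=(N/|A|)\mathbf 1_A-1$ on $U$ have mean zero. For some $\lambda=O_q(\sqrt\beta)$ they satisfy
$$|c_A|\le q,\qquad \mathbb Ec_A^2\le q-1+\lambda,\qquad |\mathbb Ec_Ac_{A'}|\le\lambda\quad(A\ne A'\in\mathcal A_y).$$
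For $T=(t_1,\dots,t_{2k})\in U^{2k}$, put
$$a_y(T)=\frac1K\sum_{A\in\mathcal A_y}\prod_{i=1}^{2k}\big(1+c_A(t_i)\big).$$
This function is nonnegative and has mean $1$. It vanishes unless $T$ lies in some $A\in\mathcal A_y$. So $(*)$ gives
$$a_y(T)\ne0,\quad z\in B,\quad y\equiv_Tz\quad\Longrightarrow\quad z=y. \tag{3}$$

We use the orthogonal decomposition $g=\sum_{S\subseteq[2k]}g_S$ of functions on the probability space $U^{2k}$ [12, Chapter 8]. The component $g_S$ depends only on the variables in $S$ and has mean zero in each of them. Its *degree* is $|S|$. The degree-$j$ part of $a_y$ has squared norm
$$\binom{2k}j\frac1{K^2}\sum_{A,A'}(\mathbb Ec_Ac_{A'})^j\le\binom{2k}j\Big(\lambda^j+\frac{(q-1+\lambda)^j}K\Big).$$
Write $a_y=b_y+a_y'+a_y''$, where the three terms collect the degrees in $[0,d_0]$, $(d_0,d_1]$ and $(d_1,2k]$. Then
$$\|b_y\|_\infty\le\tbinom{2k}{\le d_0}q^{d_0}\lesssim1,\qquad \|a_y''\|^2\le\|a_y\|^2\lesssim q^k,$$
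$$\|a_y'\|^2\le4^k\lambda^{d_0}+\tbinom{2k}{\le d_1}q^{d_1}/K\le q^{-k/2}. \tag{4}$$

### Step 3. A positive semidefinite form

For families $f=(f_y)_{y\in B}$ and $g=(g_y)_{y\in B}$ of real functions on $U^{2k}$, define
$$Q(f,g)=\mathbb E_{y,z\in B}\,\mathbb E_T\;q^{N-|T|}\mathbf 1[y\equiv_Tz]\,f_y(T)g_z(T).$$
By (3), only the terms $y=z$ contribute to $Q(a,g)$.

Both $a_y$ and $a_y^2$ are nonnegative combinations of indicators of sets $V^{2k}$ with $|V|\ge N/(2q^2)$. On each such set, (1) shows that $q^{2k-|T|}$ has mean $\lesssim1$. Together with (2) and (4), this gives
$$Q(a,a)\lesssim1,\qquad |Q(a,b)|\lesssim q^{-k}. \tag{5}$$

For $\xi\in\mathbb Z_q^U$, let $\chi_\xi$ be the corresponding character. Put
$$\omega_\xi=\frac{|\operatorname{supp}\xi|}N,\qquad I_\xi(T)=\mathbf 1[T\cap\operatorname{supp}\xi=\emptyset],\qquad \hat f_\xi=\mathbb E_{y\in B}\,\chi_\xi(y)f_y .$$
Since $\sum_\xi I_\xi(T)\chi_\xi(y-z)=q^{N-|T|}\mathbf 1[y\equiv_Tz]$, we have
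$$Q(f,g)=\sum_\xi\langle I_\xi\hat f_\xi,\hat g_\xi\rangle .$$
Split this as $Q_0+Q_1$, summing over $\omega_\xi\le\eta$ and $\omega_\xi>\eta$ respectively. Both forms are positive semidefinite. The term $\xi=0$ gives
$$Q_0(b,b)\ge1. \tag{6}$$

The same character identity for $T\in U^k$ shows that the symmetric matrix with entries $\sum_\xi(1-\omega_\xi)^k\chi_\xi(y-z)$, for $y,z\in B$, is entrywise nonnegative. Its row sums are at most $q^N\nu(y)\lesssim|B|$, by (2). Its operator norm is at most its largest row sum, so every family $f$ satisfies
$$\sum_\xi(1-\omega_\xi)^k\|\hat f_\xi\|^2\lesssim\mathbb E_y\|f_y\|^2,\qquad\sum_{\omega_\xi\le\eta}\|\hat f_\xi\|^2\lesssim e^{2\eta k}\,\mathbb E_y\|f_y\|^2. \tag{7}$$

### Step 4. The contradiction

If $g$ has degree at most $d_0$, then
$$\|I_\xi g\|^2\lesssim(1-\omega_\xi)^{2k-d_0}\|g\|^2,\qquad\|(I_\xi g)^{>d_1}\|^2\lesssim4^k\omega_\xi^{\,d_1-d_0}\|g\|^2. \tag{8}$$
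To see this, note that $I_\xi g_S$ is a function of the variables in $S$, of norm at most $\|g_S\|$, multiplied by $2k-|S|$ independent indicators. Each indicator has mean $1-\omega_\xi$ and variance at most $\omega_\xi$. This proves both bounds for $g_S$. They follow for $g$ because $\sum_S\|g_S\|\lesssim\|g\|$.

By (4), (7) and (8), $Q_1(b,b)\lesssim(1-\eta)^{k-d_0}\lesssim e^{-\eta k}$. Cauchy–Schwarz and (5) then give
$$|Q_1(a,b)|\lesssim e^{-\eta k/2}.$$
By (4) and (7),
$$|Q_0(a',b)|\lesssim e^{2\eta k}q^{-k/4}.$$
Since $\hat a''_\xi$ has only degrees above $d_1$, the second bound in (8) gives
$$|Q_0(a'',b)|\lesssim2^k\eta^{(d_1-d_0)/2}e^{2\eta k}q^{k/2}.$$
All three bounds are exponentially small, the last because $\eta\ll\theta$. Therefore
$$Q_0(b,b)=Q(a,b)-Q_1(a,b)-Q_0(a',b)-Q_0(a'',b)=o(1).$$
This contradicts (6), so $R_q(2)<1/2$.

### General $s$

Suppose that $s$-frameproof codes satisfy $|C|\ge q^{n/s-o(n)}$. Fix a small $\varepsilon>0$, and choose $s-2$ disjoint blocks of $\lfloor(1/s-\varepsilon)n\rfloor$ coordinates. Delete the $o(|C|)$ words that are determined by their values on one of these blocks.

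On each block, every remaining word agrees with some other word of the original code. The restrictions of the remaining words to the coordinates outside the blocks are therefore distinct and form a 2-frameproof code. Hence
$$1/s\le R_q(2)\big(2/s+(s-2)\varepsilon\big),$$
which is false for small $\varepsilon$. This proves Theorem 1. ∎

## 4. Nearly orthogonal trifferent codes

From now on the alphabet is $\{0,1,-1\}$. A *box* is a product of two-element subsets of the alphabet. A code is trifferent exactly when every box contains at most two codewords.

Following [1], call a code *$r$-bounded* if each word has exactly $r$ zeros. Write $E_x$ for the zero set of $x$.

**Lemma 6.** *Let $H$ be an $r$-bounded trifferent code of length $n\ge3r$.*

*(a) A set of $m$ coordinates contains $E_x$ for at most $2^{m-r+1}$ words $x$.*

*(b) For each $x\in H$ and $0\le s\le r$, at most $(4s+2)\binom{n-r}s$ words $y$ have $|E_y\setminus E_x|=s$.*

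*(c) For $0<\pi<1$, at most $2\pi^{-r}(1-\pi)^{-b}$ words have $b$ or fewer entries equal to $-1$.*

*Proof.* In each case we use a random box.

(a) Allow $0$ and a uniformly random sign at each coordinate of the given set, and allow $\{\pm1\}$ elsewhere. Each word in question lies in the box with probability $2^{-(m-r)}$.

(b) Use the same construction on the union of $E_x$ and a random $2s$-subset of its complement. The probability is $4^{-s}\binom{2s}s/\binom{n-r}s$, and $4^{-s}\binom{2s}s\ge1/(2s+1)$.

(c) Independently at each coordinate, allow $\{1,0\}$ with probability $\pi$ and $\{1,-1\}$ otherwise. ∎

**Proposition 7.** *There is an absolute $\beta>0$ such that, for all large $r$, no $r$-bounded trifferent code $H\subseteq\{0,\pm1\}^n$ satisfies*
$$r\le\beta^2n,\qquad |H|\ge2^{-(1+\beta)r}\binom nr,\qquad|\langle x,y\rangle|\le\beta n\quad(x\ne y\in H). \tag{9}$$

*Proof.* Fix $\theta=10^{-4}$ and choose $\beta\ll\eta\ll\theta$. Put
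$$k=\lfloor\theta r\rfloor,\qquad p=r-k,\qquad m=2p+3k,\qquad D=\lfloor\eta r\rfloor .$$
In this proof, $X\lesssim Y$ means that $X\le2^{\varepsilon r}Y$ for large $r$, where $\varepsilon$ can be made arbitrarily small by the choice of $\eta$ and $\beta$.

Suppose that $H$ satisfies (9). By Lemma 6(a), we can discard at most half of its words so that the zero sets are distinct.

Let $x\ne y$ be words and let $a\le m$. If $A$ is a uniformly random $a$-subset of the complement of $E_x\cup E_y$, then Lemma 4 with $\lambda=3\beta$ gives
$$\Big|\mathbb E_A\prod_{i\in A}x_iy_i\Big|\le(15\beta)^a. \tag{10}$$

### Sampling coordinates

Partition $[m]=J\sqcup K$ with $|J|=2p$ and $|K|=3k$. The letters $X,Y,Z$ range over subsets of $[m]$ having $p$ elements in $J$ and $k$ elements in $K$. Write $X\sim Y$ if $X\cap K=Y\cap K$.

Let $\iota:[m]\to[n]$ be a uniformly random injection. Call $X$ *present* if $\iota(X)=E_x$ for some $x\in H$, and call $x$ the word of $X$. By Lemma 6(a), at most $2^{p+2k+1}$ sets are present. Their expected number is
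$$\mu=\frac{|H|}{\binom nr}\binom{2p}p\binom{3k}k\gtrsim2^p(27/8)^k. \tag{11}$$

Let $\Pi_s$ be the expected number of ordered present pairs $X\sim Y$ with $|X\setminus Y|=s$. Given $\iota(X)$, the set $\iota(Y)$ is uniform among $\binom rs\binom{n-r}s$ possibilities. Lemma 6(b) therefore gives
$$\Pi_s\le(4s+2)\,\mu\,\frac{\binom ps^2}{\binom rs}\lesssim\mu\binom ps(1-s/r)^k .$$
We have $1-s/r\le\frac12e^{1-2s/r}$ and
$$\sum_s\binom pse^{k(1-2s/r)}=e^{k^2/r}\big(2\cosh(k/r)\big)^p\le2^pe^{2\theta k}.$$
These facts, and the binomial tail bound, give
$$\sum_s\Pi_s\lesssim\mu2^{p-k}e^{2\theta k},\qquad\sum_{s<0.48p}\Pi_s\lesssim\mu2^{0.999p}. \tag{12}$$

### The functions

Let $\sigma\in\{\pm1\}^m$ be uniform and independent of $\iota$. If $X$ is present with word $x$, put
$$\phi_X=\prod_{a\in[m]}\big(1+\sigma_ax_{\iota(a)}\big).$$
Otherwise put $\phi_X=0$. Let $\mathbb E_K$ denote averaging over the signs indexed by $K$, and put $\psi_X=\mathbb E_K\phi_X$. Then $\psi_X$ takes values in $\{0,2^p\}$.

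Degrees and Fourier coefficients refer to the expansion in $\sigma$, with $\iota$ fixed. For present $X$,
$$\hat\phi_X(\alpha)=\prod_{a\in\alpha}x_{\iota(a)}\in\{0,\pm1\},$$
and this vanishes if $\alpha$ meets $X$. In particular, $|\phi_X^{\le2D}|\lesssim1$ and $|\psi_X^{\le D}|\lesssim1$.

Unmarked expectations and $L^2$ norms are over both $\iota$ and $\sigma$. For $X\ne Y$, conditioning on $\iota(X)$ and $\iota(Y)$ and using (10) gives
$$\big|\mathbb E\,\hat\phi_X(\alpha)\hat\phi_Y(\alpha)\big|\le(15\beta)^{|\alpha|}\,\mathbb P(X,Y\text{ present}). \tag{13}$$
Summing over $\alpha$, we get
$$\mathbb E\,\phi_X\phi_Y\lesssim\mathbb P(X,Y\text{ present})\qquad(X\ne Y). \tag{14}$$

Define
$$G=\sum_Z\psi_Z,\qquad F=\sum_{\substack{X\sim Y\\X\ne Y}}\mathbb E_K[\phi_X\phi_Y],\qquad\widetilde F=\sum_{X\sim Y}\mathbb E_K\big[\phi_X^{\le2D}\phi_Y^{\le2D}\big].$$
The sum defining $\widetilde F$ includes $X=Y$. Note that $G\ge0$ and $\mathbb EG=\mu$.

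Apply Parseval's identity to the part of $G$ in any range of degrees above $D$. By (13), the cross terms total at most $8^m(15\beta)^D\le1$. Each present $\psi_Z$ has $2^p$ nonzero coefficients, of which $\lesssim1$ have degree at most $4D$. Hence
$$\|G^{>D}\|^2\lesssim2^p\mu,\qquad\|G^{\le4D}-G^{\le D}\|^2\lesssim\mu. \tag{15}$$

### Step 1. Trifference makes $\mathbb E[FG^{\le D}]$ small

For present $X\sim Y$ with words $x,y$,
$$\mathbb E_K[\phi_X\phi_Y]=\psi_X\psi_Y\prod_{a\in K}\big(1+x_{\iota(a)}y_{\iota(a)}\big)\in\{0,2^{2p+2k}\}.$$
Suppose that this is nonzero and $X\ne Y$. Suppose also that a third set $Z$, with word $z$, has $\psi_Z\ne0$. Then:

- at $\iota(a)$ with $a\in J$, all of $x,y,z$ take values in $\{0,\sigma_a\}$;
- on $\iota(K)$, the words $x$ and $y$ agree;
- outside the image of $\iota$, none of the three words has a zero.

This contradicts trifference. So wherever $F\ne0$, we have $F=2^{2p+2k+1}$ and $G=2^{p+1}$.

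By (12) and (14), $\mathbb EF\lesssim\mu2^{p-k}e^{2\theta k}$. Using (15) and $\sqrt2\,e^\theta<3/2$, we obtain
$$\big|\mathbb E[FG^{\le D}]\big|\le2^{p+1}\mathbb EF+\big(2^{2p+2k+1}\mathbb EF\big)^{1/2}\|G^{>D}\|\lesssim\mu2^{2p}(3/2)^k. \tag{16}$$

### Step 2. Positivity makes $\mathbb E[\widetilde FG^{\le D}]$ large

The relation $\sim$ has $\binom{3k}k$ classes. Each class contributes to $\widetilde F$ the $\mathbb E_K$-average of a square. Cauchy–Schwarz therefore gives, pointwise,
$$\widetilde F\ge(G^{\le2D})^2\Big/\binom{3k}k .$$
Since $G\ge0$, another application gives
$$\mathbb E\big[(G^{\le2D})^2G\big]\ge\frac{\big(\mathbb E[G^{\le2D}G]\big)^2}{\mathbb EG}=\frac{\|G^{\le2D}\|^4}\mu\ge\mu^3 .$$
By (11),
$$\mathbb E[\widetilde FG]\ge\mu^3\Big/\binom{3k}k\gtrsim\mu2^{2p}(27/16)^k. \tag{17}$$

The function $\widetilde F$ has degree at most $4D$. The bound on the number of present sets gives $0\le\widetilde F\lesssim2^{2p+4k}$. So (15) and (11) imply
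$$\big|\mathbb E[\widetilde F(G-G^{\le D})]\big|\lesssim2^{2p+4k}\sqrt\mu\lesssim\mu2^{2p}. \tag{18}$$

### Step 3. Comparing $F$ and $\widetilde F$

We claim that
$$\big|\mathbb E[(F-\widetilde F)G^{\le D}]\big|\lesssim\mu2^{2p}. \tag{19}$$
Expand the left side over triples $(X,Y,Z)$ with $X\sim Y$. Since $\psi_Z$ does not depend on the signs in $K$, we can drop $\mathbb E_K$ inside the expectation. Call a triple *exceptional* if $|(X\triangle Y)\setminus Z|<0.02p$. All triples with $X=Y$ are exceptional.

*Exceptional triples.* Suppose $|X\setminus Y|\ge0.48p$. Then $Z\cap J$ contains more than $0.94p$ elements of $X\triangle Y$, so these two sets differ in fewer than $0.08p$ elements. For given $X,Y$, the number of such $Z$ is at most
$$\binom{2p}{\le0.08p}2^{3k}\le2^{p/2+3k}.$$
If instead $|X\setminus Y|<0.48p$, we use the fact that at most $2^{p+2k+1}$ sets $Z$ are present.

Bound every truncated factor by $\lesssim1$, and use (14) for $\phi_X\phi_Y$. By (12), the exceptional triples contribute
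$$\lesssim2^{p/2+3k}\sum_s\Pi_s+2^{p+2k}\sum_{s<0.48p}\Pi_s\lesssim\mu\big(2^{1.5p+3k}+2^{1.999p+2k}\big)\lesssim\mu2^{2p}.$$

*Other triples.* Each of these contributes a sum of terms
$$\mathbb E_\iota\big[\hat\phi_X(\alpha)\,\hat\phi_Y(\alpha')\,\hat\phi_Z(\omega)\big], \tag{20}$$
where
$$\alpha\cap X=\alpha'\cap Y=\emptyset,\qquad\omega=\alpha\triangle\alpha'\subseteq J,\qquad|\omega|\le D,\qquad\max(|\alpha|,|\alpha'|)>2D .$$
In particular, both $\alpha$ and $\alpha'$ have more than $D$ elements.

By symmetry we may assume $|X\setminus(Y\cup Z)|\ge0.01p$. Then $P=X\setminus(Y\cup Z\cup\omega)$ has at least $D$ elements. It is disjoint from $\alpha'$, because $\alpha'\subseteq\alpha\cup\omega$. So the last two factors in (20) depend only on the restriction of $\iota$ to $[m]\setminus P$.

Let $\iota'$ be a conditionally independent copy of $\iota$ given this restriction. By Cauchy–Schwarz, the square of (20) is at most
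$$\mathbb E\big[\hat\phi_X^{\,\iota}(\alpha)\,\hat\phi_X^{\,\iota'}(\alpha)\big].$$
The event $\iota(X)=\iota'(X)$ has probability $\binom{n-m+|P|}{|P|}^{-1}\le\beta^D$.

The joint law of $\iota$ and $\iota'$ is invariant under permutations of $[n]$. So, given $\iota(X)$ and $\iota'(X)$, the set $\iota(\alpha)=\iota'(\alpha)$ is uniform among the sets of its size disjoint from both. When $\iota(X)\ne\iota'(X)$, inequality (10) bounds the conditional expectation by $(15\beta)^D$.

Thus (20) has absolute value at most $2(15\beta)^{D/2}$. There are at most $2^{5m}$ terms in all, and their total is at most $1$ because $\beta\ll\eta$. This proves (19).

Finally, (16)–(19) give $(27/16)^k\lesssim(3/2)^k$. This is false, since $k=\lfloor10^{-4}r\rfloor$. ∎

## 5. Proof of Theorem 2

Suppose that $\operatorname{Tr}(n)\ge e^{-o(n)}(3/2)^n$ along a sequence $n\to\infty$. We construct codes satisfying (9) with $r$ arbitrarily large, contrary to Proposition 7.

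### Step 1. The smallest critical distance

For a trifferent code $C$ of length $n$ and $d\ge1$, let $A_d$ be the number of ordered pairs of codewords at Hamming distance $d$. Put
$$w_d(C)=A_d\,2^{n-d}3^{-n}.$$
This is the expected number of such pairs in a uniformly random box.

Let $\Delta\subseteq[0,1]$ be the set of limits of $d/n$ along sequences of trifferent codes with $n\to\infty$ and $w_d\ge e^{-o(n)}$. A diagonal argument shows that $\Delta$ is closed. If a closed set $\Gamma\subseteq[0,1]$ is disjoint from $\Delta$, there is $c>0$ such that $w_d(C)\le e^{-cn}$ for all trifferent codes of large length and all $d/n\in\Gamma$. Otherwise a convergent subsequence would give a point of $\Gamma\cap\Delta$.

Let $\operatorname{ag}(x,u)$ be the number of coordinates in which $x$ and $u$ agree. For a small constant $\gamma>0$, put $p=\lfloor\gamma n\rfloor$ and
$$C(u)=\{x\in C:\operatorname{ag}(x,u)\le2p\}\qquad(u\in\{0,\pm1\}^n).$$
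At most two codewords have any prescribed agreement set with $u$, since such words lie in a box.

For a pair at distance $d$, at most $2^{n-d}$ words $u$ have prescribed agreement sets with both members. So for uniform $u$, the expected number of ordered pairs at distance $d$ in $C(u)$ is at most $\binom n{\le2p}^2w_d$. This proves the following.

$(**)$ If $\Gamma$ is closed and disjoint from $\Delta$, and $\gamma$ is small enough, then the expected number of pairs of distinct words in $C(u)$ with relative distance in $\Gamma$ is exponentially small in $n$.

*The set $\Delta$ is nonempty.* Otherwise $(**)$ with $\Gamma=[0,1]$ gives $\mathbb E|C(u)|\le1+o(1)$. But for the codes we have assumed to exist,
$$\mathbb E|C(u)|\ge|C|\binom np2^{n-p}3^{-n}\ge e^{-o(n)}\Big(\frac n{2p}\Big)^p\to\infty .$$

*The set $\Delta$ does not contain $0$.* If distinct codewords $x,y$ differ exactly on $S$, trifference forbids a third codeword from agreeing with either of them on $S$. The pair is therefore determined by $S$ and its values on $S$. Hence $A_d\le\binom nd6^d$, so $w_d\le\binom nd3^d(2/3)^n$. This is exponentially small when $d=o(n)$.

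Put $\delta=\min\Delta>0$. From now on, fix a sequence of codes $C$ and distances $d$ with $d/n\to\delta$ and $w_d\ge e^{-o(n)}$. Let $\tau>0$ be small, and put
$$t=\lceil1/\tau\rceil+1,\qquad\kappa=\delta^t/3 .$$
Choose $\gamma$ sufficiently small in terms of $\tau$ and $\delta$. In particular, $p\le\tau d$.

Call $u$ *clean* if distinct words of $C(u)$ have distance at least $(1-\tau)d$. By $(**)$ with $\Gamma=[0,(1-\tau/2)\delta]$, all but an exponentially small fraction of words $u$ are clean.

### Step 2. Finding common neighbours

For $y\in C$ and $u$ with $\operatorname{ag}(y,u)=0$, put
$$N(y,u)=\{x\in C:\ x\text{ has distance }d\text{ from }y,\ \operatorname{ag}(x,u)=p\}\subseteq C(u).$$
There are at most $2\cdot3^n$ such pairs $(y,u)$, and
$$\sum_{(y,u)}|N(y,u)|=A_d\,2^{n-d}\binom dp=w_d\,3^n\binom dp .$$
Rename the symbols in each coordinate so that $u$ is all $0$ and $y$ is all $1$. Each word of $N(y,u)$ then has $p$ zeros and $d-p$ entries $-1$. For $\pi=p/d$ we have the standard inequality
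$$\pi^{-p}(1-\pi)^{-(d-p)}\le(d+1)\binom dp. \tag{21}$$
So Lemma 6(c) gives $|N(y,u)|\le2(d+1)\binom dp$.

Call $(y,u)$ *rich* if $u$ is clean and $|N(y,u)|\ge\frac14w_d\binom dp$. The pairs failing the size condition contribute at most half of the sum above. Hence at least $e^{-o(n)}3^n$ pairs are rich.

A *configuration* consists of a rich pair $(y,u)$ and distinct words $x^1,\dots,x^t\in N(y,u)$ such that, in at least $\kappa n$ coordinates, every $x^j$ differs from $y$. For independent uniform $x^j\in N(y,u)$, convexity shows that the expected fraction of such coordinates is at least $(d/n)^t=3\kappa-o(1)$. Repetitions have probability $o(1)$. So, for each rich pair, a fraction at least $\kappa$ of the $t$-tuples give configurations. The total number of configurations is at least
$$e^{-o(n)}3^n(d/p)^{tp}. \tag{22}$$

Call a configuration *good* if $C(u)$ contains $t$ distinct words, each at distance $d$ from all of $x^1,\dots,x^t$. Otherwise call it *bad*. We claim that almost all configurations are good.

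Take a bad configuration, and a $p$-set $P$ of coordinates in which every $x^j$ differs from $y$. There are at least $(\kappa n/p)^p$ choices of $P$. Let $v$ equal $y$ on $P$ and $u$ elsewhere, and map these data to $(v,x^1,\dots,x^t)$. Since $\operatorname{ag}(x^j,v)\le p$, the number of images is at most
$$3^n\Big(2\binom n{\le p}\Big)^t\le3^n2^t(en/p)^{tp}.$$

Fix an image and one of its preimages, with data $(y,u,P)$. Any preimage $(y',u',P')$ has $\operatorname{ag}(y',v)=p$, and hence $y'\in C(u)$. Also, $y'$ is at distance $d$ from every $x^j$. Since the fixed configuration is bad, there are fewer than $t$ choices for $y'$. The words $y'$ and $v$ determine $P'$ and leave at most $2^p$ choices for $u'$. So each image has at most $t2^p$ preimages.

Comparing with (22), the proportion of bad configurations is at most
$$e^{o(n)}\big(2(e/\delta)^t\gamma/\kappa\big)^p=o(1),$$
provided $\gamma$ is small enough. This proves the claim.

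Fix a rich pair $(y,u)$ for which a fraction at least $\kappa/2$ of all $t$-tuples in $N(y,u)$ give good configurations.

### Step 3. A nearly equidistant subcode

Let $\bar d(A,B)$ be the mean distance between independent uniform elements of the sets $A$ and $B$. Then
$$\bar d(A,A)+\bar d(B,B)\le2\bar d(A,B). \tag{23}$$
Indeed, the difference of the two sides is the sum, over coordinates, of the squared Euclidean distance between the two distributions of symbols.

Since $u$ is clean, every set $A\subseteq C(u)$ with at least $t-1$ elements satisfies
$$\bar d(A,A)\ge(1-\tau)^2d\ge(1-2\tau)d .$$
Apply (23) to a good tuple and its $t$ common neighbours. The tuple has mean distance at most $(1+2\tau)d$. So one of its members has mean distance at most $(1+4\tau)d$ from the other $t-1$.

By averaging, there are sets $A,B\subseteq N(y,u)$ with $|A|=t-1$ and $|B|\ge\kappa|N(y,u)|/(2t)$ such that $\bar d(A,B)\le(1+4\tau)d$. Apply (23) again, and rename symbols so that $u$ is all $0$. We have found a $p$-bounded trifferent code $B$ with
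$$|B|\ge e^{-o(n)}\binom dp,\qquad\text{minimum distance at least }(1-\tau)d,\qquad\bar d(B,B)\le(1+10\tau)d. \tag{24}$$

### Step 4. Removing the unbalanced coordinates

All $O(\cdot)$ constants in this step are absolute.

Change signs so that, in each coordinate of $B$, the symbol $-1$ is no more frequent than $1$. Let $f_i\le1/2$ be the frequency of $-1$ in coordinate $i$. By (24),
$$\sum_if_i\le\sum_i2f_i(1-f_i)\le(1+10\tau)d .$$
By Lemma 6(c) and (21), the number of words with at most $d-p-\tau d$ entries $-1$ is at most
$$2(d+1)\binom dpe^{-\tau p}=o(|B|).$$
Hence $\sum_if_i\ge(1-3\tau)d$, and so $\sum_if_i(1-2f_i)\le13\tau d$.

Let $I=\{i:1-2f_i\le\sqrt\tau\}$ and $n'=|I|$. It follows that
$$n'\le(2+O(\sqrt\tau))d,\qquad\sum_{i\notin I}f_i\le13\sqrt\tau\,d .$$
At least half of the words have at most $26\sqrt\tau\,d$ entries $-1$ outside $I$. Among them, keep a fraction at least $1/(p+1)$ having a common number $z$ of zeros outside $I$.

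Put $L=\tau^{-1/4}$ and $\pi=Lp/d\le1/2$. Independently at each coordinate outside $I$, allow $\{1,0\}$ with probability $\pi$ and $\{1,-1\}$ otherwise. Each word that we kept survives with probability at least
$$\pi^z(1-\pi)^{26\sqrt\tau d}\ge\pi^ze^{-52\tau^{1/4}p}.$$
Fix a choice with at least the expected number of survivors. Let $H$ consist of their restrictions to $I$.

Two survivors differ in at most $52\sqrt\tau\,d+2p$ coordinates outside $I$. Their restrictions therefore have distance at least $(1-O(\sqrt\tau))d$, and in particular are distinct. At most two symbols survive in each coordinate outside $I$, so $H$ is trifferent. It is $r$-bounded with $r=p-z$. Since $\binom dp\ge\binom dr\big((d-p)/p\big)^z$,
$$|H|\ge e^{-O(\tau^{1/4})p}\,L^z\binom dr. \tag{25}$$

On the other hand, $n'\le3d$ gives $|H|\le2\binom{n'}r\le2\cdot9^p\binom dr$. For small $\tau$ this forces $z\le p/2$. Thus $p/2\le r\le p$, and both $r$ and $|H|$ tend to infinity. The distance bound now gives $n'\ge d/2$.

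Use (25) and $\binom dr/\binom{n'}r\ge((d-r)/n')^r$. We obtain
$$r\le2\tau n',\qquad|H|\ge2^{-(1+O(\tau^{1/4}))r}\binom{n'}r .$$
Distinct words of $H$ have opposite signs in at least $(1-O(\sqrt\tau))d-2r$ coordinates. Their inner product is therefore at most $O(\sqrt\tau)n'$.

Apply Lemma 3 to the vectors $x/\sqrt{n'}$ for $x\in H$. Each word has an inner product of absolute value $O(\tau^{1/4})n'$ with all other words, apart from a number bounded in terms of $\tau$. A greedy selection keeps a fraction of $H$ that depends only on $\tau$, and in which
$$|\langle x,x'\rangle|=O(\tau^{1/4})\,n'\qquad(x\ne x').$$

For small enough $\tau$ and large $n$, this code satisfies (9), with length $n'$ and the absolute constant $\beta$ of Proposition 7. This contradiction proves Theorem 2. ∎
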